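# Learning Gowers structure without an inverse theorem, and the online complexity of every linear-invariant property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the cost of testing any linear-invariant property of functions on $\mathbb F_p^n$ grows when an online adversary erases or corrupts $t$ values per query. For large $t$, either no number of queries independent of $n$ suffices, or the complexity is $\Theta(\log^{k-1}t)$ for an integer $k$ defined in the ordinary testing model. Every testable affine-invariant property is of the second kind.

The main tool is an elementary bound on the metric entropy of Gowers dual functions, polynomial in the accuracy and valid on every finite group. The same idea gives a polynomial-time algorithm that learns any bounded function from queries, up to a small error in any fixed Gowers norm. As a result, polynomials of every constant degree are agnostically learnable in polynomial time, improperly, with membership queries under the uniform distribution. This was previously known for degrees 1 and 2.

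## 1. Introduction

### 1.1 Testing against an online adversary

In the model of Kalemaj, Raskhodnikova and Varma [KRV], an adversary may *erase* or *corrupt* $t$ input values after each query. It knows the input and the past queries, but not the tester's future coins. A *fixed-rate* adversary loses any unused allowance, while a *budget-managing* adversary may save it [BKMR]. Of these four models, fixed-rate erasure is the weakest and budget-managing corruption is the strongest.

**Previous results.** Algebraic properties have so far been treated one family at a time.

- Linearity needs $\Theta(\log t)$ queries [KRV, BKMR].
- Kelman, Meir, Nayak and Raskhodnikova [KMNR] test homomorphisms between arbitrary finite groups with $O(1/\varepsilon+\log t)$ queries.
- Degree $d$ needs $\Omega(\log^d t)$ queries [BKMR]. Minzer and Zheng [MZ] gave a tester with $\log^{O(d)}t$ queries. Kelman, Meir and Zheng [KMZ] obtained the optimal $O(\log^d t)$ and also treated lifted affine-invariant codes.

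All these properties are codes with few codewords. A general testable property, such as triangle-freeness, can have doubly exponentially many members. The framework of [KMNR] turns an unpredictable test into a resilient one, but the unpredictable test must be found by hand. We determine, for all linear-invariant properties, when a resilient tester exists and what it costs.

Fix a prime $p$ and a finite alphabet $\Sigma$. A *problem* $\Pi$ specifies, for each $n$, disjoint sets of YES and NO functions $\mathbb F_p^n\to\Sigma$. Examples are $\varepsilon$-testing and tolerant testing with fixed distance parameters. The problem is *linear-invariant* if both sets are closed under composition with $\mathrm{GL}_n(\mathbb F_p)$. It is *affine-invariant* if they are also closed under translations.

A *$q$-query test* is a distribution over decision trees of depth at most $q$, run without an adversary. It has *gap* $\gamma$ if, for some $\theta$, it accepts YES inputs with probability at least $\theta+\gamma$ and NO inputs with probability at most $\theta$. Tests may depend on $n$.

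**Definition.** A test is *$k$-independent* if, on every branch, the distinct nonzero queries $v_1,\dots,v_j$ have linearly independent tensor powers $v_1^{\otimes k},\dots,v_j^{\otimes k}$. The *order* $k(\Pi)$ is the least $k\ge1$ for which there are constants $q$ and $\gamma>0$ such that $\Pi$ has a $k$-independent $q$-query test of gap $\gamma$ for all large $n$. If there is no such $k$, put $k(\Pi)=\infty$.

Let $Q_\Pi(n,t)$ be the least number of queries needed to solve $\Pi$ with probability $2/3$ against every $t$-online adversary. Put $Q_\Pi(t)=\limsup_n Q_\Pi(n,t)$.

**Theorem 1 (classification).** Let $\Pi$ be linear-invariant and let $k=k(\Pi)$. In each of the four models:

- **(a)** If $k=1$, then $Q_\Pi(t)=O(1)$. If $2\le k<\infty$, then $Q_\Pi(t)=\Theta(\log^{k-1}t)$ as $t\to\infty$. Nonadaptive testers attain the upper bounds.
- **(b)** If $k=\infty$, then $Q_\Pi(t)=\infty$ for every $t\ge p$.
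- **(c)** Suppose $\Pi$ has a $q$-query test of constant gap for all large $n$, where $q\ge2$. If $p=2$, then $k\le\lceil\log_2q\rceil$. If $\Pi$ is affine-invariant, then $k\le q-1$.

Thus every constant-query testable affine-invariant property is testable against online corruptions with $\mathrm{polylog}(t)$ queries. The same holds for linear-invariant properties over $\mathbb F_2$. Moreover, corruptions cost only a constant factor more than erasures, with the factor depending on $\Pi$.

For example, Green's three-query test for triangle-freeness on $\mathbb F_2^n$ [Gr] yields an $O(\log t)$-query online tester. The $2^{d+1}$-query test for degree $d$ shows that the first bound in (c) is sharp.

### 1.2 Learning up to a small Gowers norm

Let $G$ be a finite group with $|G|\ge2$. Inner products and $L^p$ norms of functions use the uniform probability measure. For $h\in G^k$ and $\omega\in\{0,1\}^k$, write $h^\omega=h_1^{\omega_1}\cdots h_k^{\omega_k}$. For $u:G\to[-1,1]$, define
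$$D_ku(x)=\mathbb E_{h\in G^k}\prod_{\omega\ne0}u(h^\omega x),\qquad \|u\|_{U^k}^{2^k}=\langle u,D_ku\rangle .$$
For abelian $G$ these are the usual dual function and Gowers norm. For general $G$ we use only that $\langle u,D_ku\rangle\ge0$.

**Previous results.** Inverse theorems provide a small family of test functions that detects a large $U^k$ norm. On $\mathbb F_p^n$ the qualitative theorem is known for all $k$ [TZ]. Polynomial bounds are known for $k=3$ [GGMT] and $k=4$ [GP]. For general $k$, quasipolynomial bounds are known in high characteristic [Mi] and in the integer setting [LSS].

We obtain a small family with polynomial bounds for every $k$ and every group, by not requiring its members to be algebraic.

**Theorem 2 (entropy and sampling).** Let $k\ge1$ and $\eta,\varepsilon,\delta\in(0,1/2]$.

- **(a)** There is a family $\mathcal F$ of functions $G\to[-1,1]$ with
$$\log|\mathcal F|\le C_k\,(\eta^{-4}\log|G|)^{k-1}\log(1/\eta)$$
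such that every $u:G\to[-1,1]$ satisfies $\|D_ku-\phi\|_2\le\eta$ for some $\phi\in\mathcal F$. In particular, $\langle u,\phi\rangle\ge\|u\|_{U^k}^{2^k}-\eta$.
- **(b)** Let $f:G\to[0,1]$ be unknown. From its values at $C_k\,\varepsilon^{-k2^{k+2}}(\log|G|)^{k-1}\log(1/\delta)$ independent uniform points, one can produce $g:G\to[0,1]$ with $\|f-g\|_{U^k}\le\varepsilon$ with probability at least $1-\delta$.

The exponent $k-1$ in (a) is optimal. On $\mathbb F_2^n$, the $2^{\Omega_k(n^{k-1})}$ functions $(-1)^P$ with $\deg P<k$ are their own duals and are $\Omega_k(1)$ apart.

Algorithmic inverse theorems are called higher-order Goldreich–Levin theorems. The known results on $\mathbb F_2^n$ are as follows.

| Norm | Cost | Source |
|---|---|---|
| $U^2$ | $\mathrm{poly}(n,1/\varepsilon)$ | Goldreich–Levin [GL] |
| $U^3$ | $\mathrm{poly}(n,1/\varepsilon)$ | Arunachalam–Dutt–Grewal–Gupte [ADGG], following [TW, BC] |
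| $U^4$ | $\mathrm{poly}(n)\exp(\mathrm{quasipoly}(1/\varepsilon))$ | Kim–Li–Tidor [KLT] |

For $k\ge5$ and arbitrary bounded functions on $\mathbb F_2^n$, I know of no earlier polynomial-time algorithm, even for fixed $\varepsilon$. The algorithms in the table output polynomial phases. Ours outputs a circuit, which has no access to the input oracle.

Call $G$ *$\ell$-explicit* if:

- elements have $\ell$-bit encodings;
- multiplication, inversion and uniform sampling take time $\mathrm{poly}(\ell)$;
- we are given a set $S\ni1$ of size at most $\ell$, and a deterministic $\mathrm{poly}(\ell)$-time procedure that writes any element as a product of $\ell$ elements of $S$.

By binary expansion, every group $\mathbb Z_{N_1}\times\dots\times\mathbb Z_{N_r}$ is $O(\log|G|)$-explicit. Oracle values are dyadic rationals, and we suppress factors polynomial in their bit length.

**Theorem 3 (polynomial-time learning).** Let $G$ be $\ell$-explicit, $k\ge1$ and $0<\varepsilon<1$. Randomized algorithms running in time $(2\ell/\varepsilon)^{2^{O(k)}}$ do the following.

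- **(a)** Given queries to $u:G\to[-1,1]$, output a circuit $\phi:G\to[-1,1]$ with $\mathbb E\|\phi-D_ku\|_1\le\varepsilon$.
- **(b)** Given queries to $f:G\to[0,1]$, output a circuit $g:G\to[0,1]$ with $\|f-g\|_{U^k}\le\varepsilon$ with probability at least $9/10$.

In particular, for fixed $k$, every $u$ with $\|u\|_{U^k}\ge\varepsilon$ has correlation at least $\varepsilon^{2^k}/2$ with a circuit of size $\mathrm{poly}(\ell/\varepsilon)$.

**Corollary 4 (agnostic learning of Reed–Muller codes).** Given queries to any $f:\mathbb F_p^n\to\mathbb F_p$, one can find in time $(np/\varepsilon)^{2^{O(d)}}$ a circuit $h$ such that, with probability at least $9/10$,
$$\Pr_x[h(x)\ne f(x)]\le\min_{\deg P\le d}\Pr_x[P(x)\ne f(x)]+\varepsilon .$$

The case $p=d=2$ was obtained in [ADGG], by making the proof of the polynomial Freiman–Ruzsa theorem algorithmic.

**Scope.** Theorems 1 and 2 bound queries, not time. Theorem 3 does not prove the polynomial inverse conjecture, and Corollary 4 does not find a nearby polynomial. The questions in [KMNR] about arbitrary pairs of groups are not settled here.

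### 1.3 Method and credits

A dual function of order $k$ comes from a kernel that has low approximate rank and whose diagonals are dual functions of order $k-1$. About $\log|G|$ diagonals determine such a kernel, which gives Theorem 2. For Theorem 3, we learn polynomially many diagonals recursively. We then carry known values of the dual function along a path by ridge regression. Each step is a contraction in a Hilbert space, so errors add instead of multiplying.

Several ingredients have precedents.

- Kernels with lower-order diagonals appear in Tao's uniformly almost periodic functions [Ta] and in the spectral approach of [CGS].
- Matrix completion from an expander is from [HSS].
- Sampling inside a random subspace is from [MZ, KMZ], and the lower-bound adversary is adapted from [BKMR].
- The final boosting step follows [TTV, KK].

We use two substantial external results. Theorem 3 needs neither.

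**Fact A** (Alon–Roichman [AR], in the quantitative form of [CM]). For $0<\lambda<1$ there is a multiset $S\subseteq G$ of size $O(\lambda^{-2}\log|G|)$ such that every $\psi:G\to[-1,1]$ satisfies
$$\big|\mathbb E_{x\in G,\,s\in S}\,\psi(x)\psi(xs)-(\mathbb E\psi)^2\big|\le\lambda .$$

**Fact B** (true complexity). Let $v_1,\dots,v_j\in\mathbb F_p^n$, with $j\le q$, have linearly independent $k$-th tensor powers. Let $B:\mathbb F_p^n\to\mathbb F_p^r$ be a uniformly random linear map. Then, for all $u_i:\mathbb F_p^r\to[-1,1]$,
$$\Big|\mathbb E_B\prod_i u_i(Bv_i)\Big|\le\min_i\|u_i\|_{U^k}^{c},\qquad c=c(p,q)>0 .$$

Gowers and Wolf [GW] conjectured the qualitative form of Fact B, and it was proved for all $p$ in [HHL]. The polynomial form is due to Manners [Ma, Theorem 1.1.5]. To match his notation, write the $v_i$ in a basis of their span.

## 2. The kernel

Fix $k\ge2$ and $u:G\to[-1,1]$. In the real Hilbert space $\mathcal H=L^2(G^{k-1})$, define
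$$a(x)(h)=\prod_{\omega\in\{0,1\}^{k-1}\setminus\{0\}}u(h^\omega x),\qquad \mu=\mathbb E_y\,u(y)a(y).$$
Then $\|a(x)\|\le1$ and $\|\mu\|\le1$. Put $K_u(x,y)=\langle a(x),a(y)\rangle$ and $u_s(x)=u(x)u(xs)$.

**Lemma 5.** For all $x,s\in G$,
$$D_ku(x)=\mathbb E_y\,K_u(x,y)u(y)=\langle a(x),\mu\rangle,\tag{1}$$
$$K_u(x,xs)=D_{k-1}u_s(x).\tag{2}$$

*Proof.* In the definition of $D_ku(x)$, substitute $y=h_kx$. The factors with $\omega_k=0$ give $a(x)$, and those with $\omega_k=1$ give $u(y)a(y)$. This proves (1). Identity (2) follows from $u(h^\omega x)\,u(h^\omega xs)=u_s(h^\omega x)$. ∎

By (1), $\langle u,D_ku\rangle=\|\mu\|^2\ge0$. For $k=1$, the dual function is the constant $\mathbb Eu$.

## 3. Proof of Theorem 2

**(a)** Let $N_k(\eta)$ be the least size of such a family. Constant functions show that $N_1(\eta)\le3/\eta$.

Let $k\ge2$, and take $S$ from Fact A with $\lambda=\eta^2/32$. Consider two functions $u,v:G\to[-1,1]$. Each of the pointwise products $K_u^2$, $K_uK_v$ and $K_v^2$ is an average of functions $\psi(x)\psi(y)$ with $|\psi|\le1$. Expand $(K_u-K_v)^2$, apply Fact A to each term, and use (2). This gives
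$$\|K_u-K_v\|_2^2\le\mathbb E_{s\in S}\|D_{k-1}u_s-D_{k-1}v_s\|_2^2+4\lambda.\tag{3}$$

Fix an optimal family of order $k-1$ and accuracy $\eta/8$. Label $u$ by recording, for each $s\in S$, a member of this family within $\eta/8$ of $D_{k-1}u_s$. There are at most $N_{k-1}(\eta/8)^{|S|}$ labels. Choose one representative for each label that occurs.

If $v$ represents the label of $u$, then (3) gives
$$\|K_u-K_v\|_2^2\le\eta^2/16+\eta^2/8<\eta^2/4 .$$
By (1) and Cauchy–Schwarz, $D_ku$ is within $\eta/2$ in $L^2$ of the function $w=\mathbb E_yK_v(\cdot,y)u(y)$.

We approximate $w$ by Maurey's sampling argument. Let $R=\lceil4/\eta^2\rceil$. Draw independent pairs $(y_j,\beta_j)\in G\times\{\pm1\}$ with $y_j$ uniform and $\mathbb E[\beta_j\mid y_j]=u(y_j)$. The function
$$\frac1R\sum_{j=1}^R\beta_jK_v(\cdot,y_j)\tag{4}$$
has expected squared distance at most $1/R$ from $w$. Hence some function of the form (4) is within $\eta$ of $D_ku$.

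Take all functions (4), over all representatives $v$. This shows
$$\log N_k(\eta)\le O(\eta^{-4}\log|G|)\cdot\log N_{k-1}(\eta/8)+R\log(2|G|),$$
and (a) follows by induction on $k$.

**(b)** Take $\mathcal F$ from (a) with $\eta=\varepsilon^{2^k}/3$. By Hoeffding's inequality, $O(\eta^{-2}\log(2|\mathcal F|/\delta))$ samples estimate every $\langle f,\phi\rangle$, $\phi\in\mathcal F$, to within $\eta$, with probability at least $1-\delta$. This number is within the stated bound.

Output any $g:G\to[0,1]$ whose inner products with $\mathcal F$ are all within $\eta$ of the estimates. When the estimates are accurate, such a $g$ exists because $f$ qualifies. Then $u=f-g$ satisfies $|\langle u,\phi\rangle|\le2\eta$ for every $\phi\in\mathcal F$. By (a), $\|u\|_{U^k}^{2^k}\le3\eta$. ∎

## 4. Proof of Theorem 1

### 4.1 The upper bound

**Proposition 6.** There is $C=C(p,|\Sigma|,q,k)$ with the following property. Suppose a linear-invariant problem on $\mathbb F_p^n$ has a $k$-independent $q$-query test of gap $\gamma\le1/2$, and let $2\le t\le p^n(\gamma/n)^C$. Then a nonadaptive tester with at most $\gamma^{-C}(\log_2t)^{k-1}$ queries solves the problem against every $t$-online budget-managing adversary, with erasures or corruptions.

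*Proof.* Query $f(0)$ first, before the adversary can act. Hard-wire its value into the test and remove repeated queries. Every branch now queries distinct nonzero points.

Let $\alpha$ be the probability that the test accepts $f\circ L$ for a uniform $L\in\mathrm{GL}_n(\mathbb F_p)$. By invariance, $\alpha\ge\theta+\gamma$ on YES inputs and $\alpha\le\theta$ on NO inputs. We estimate $\alpha$, at first ignoring the adversary.

*A polynomial for the acceptance probability.* Fix $r\le n$. For a tuple $g=(g_\sigma)_{\sigma\in\Sigma}$ of functions $\mathbb F_p^r\to[0,1]$, put
$$\tau(g)=\mathbb E_{\text{tree}}\sum_{\text{accepting branches}}\mathbb E_B\prod_i g_{\sigma_i}(Bv_i).$$
Here $(v_i,\sigma_i)$ are the queries and answers on the branch, and $B$ is as in Fact B. A tree has at most $|\Sigma|^q$ branches. Replacing one factor at a time and applying Fact B gives
$$|\tau(g)-\tau(g')|\le q|\Sigma|^q\max_\sigma\|g_\sigma-g'_\sigma\|_{U^k}^c.\tag{5}$$

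Let $A:\mathbb F_p^r\to\mathbb F_p^n$ be a uniform injective linear map, and put $f^A_\sigma(x)=\mathbf 1[f(Ax)=\sigma]$. Then $\tau(f^A)$ is an acceptance probability, so it lies in $[0,1]$.

Let $W$ be the span of the queries on one branch. The map $B$ is injective on $W$ except with probability at most $p^{q-r}$. For each $B$ injective on $W$, the map $AB|_W$ is a uniform injection, just as $L|_W$ is. Therefore
$$|\mathbb E_A\tau(f^A)-\alpha|\le|\Sigma|^qp^{q-r}.\tag{6}$$

*One trial.* Choose $A$ and query $f(Ax)$ at independent uniform points $x\in\mathbb F_p^r$. Apply Theorem 2(b) to each $f^A_\sigma$, with parameters given by
$$q|\Sigma|^q\varepsilon^c=\gamma/12,\qquad \delta=\gamma/(12|\Sigma|).$$
This produces a tuple $g$. Let $Z$ be $\tau(g)$ clipped to $[0,1]$. If $|\Sigma|^qp^{q-r}\le\gamma/12$, then (5) and (6) give $|\mathbb EZ-\alpha|\le\gamma/4$.

*The tester.* Run $\lceil40/\gamma^2\rceil$ independent trials, and accept if the mean of the $Z$'s exceeds $\theta+\gamma/2$. By Chebyshev's inequality, the error probability is at most $1/10$. The number of queries is at most $M(r)=\gamma^{-C_1}r^{k-1}$, where $C_1=C_1(p,|\Sigma|,q,k)$.

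Choose the least $r\ge1$ with $p^r\ge10\,t\,M(r)^2$. If $C_1$ is large enough, this also ensures $|\Sigma|^qp^{q-r}\le\gamma/12$. If $C$ is large enough, the hypothesis on $t$ gives $r\le n$. Finally, $r=O(\log t+\log(1/\gamma))$, which gives the query bound.

*The adversary.* At any time, at most $tM(r)$ entries have been altered. Given the past and the maps $A$, each query after the first is uniform on a set of size $p^r$. So the probability that any query meets an altered entry is at most $tM(r)^2/p^r\le1/10$. If none does, the execution is the one analysed above. The total error is at most $1/5$. ∎

This proves the upper bounds in Theorem 1(a).

### 4.2 The lower bound

**Lemma 7.** Let $1\le d\le r$. If $X\subseteq\mathbb F_p^n\setminus\{0\}$ and $|X|\ge p^{r+1}$, then $\{x^{\otimes d}:x\in X\}$ spans a space of dimension at least $\frac12\binom rd$.

*Proof.* Choose $p^r$ pairwise non-proportional vectors in $X$, and let $\pi:\mathbb F_p^n\to\mathbb F_p^r$ be a uniform linear map. The images of the chosen vectors are uniform and pairwise independent. For fixed $w$, the number of them mapped to $w$ has mean $1$ and second moment at most $2$. Hence $\Pr[w\in\pi(X)]\ge1/2$.

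So, for some $\pi$, the set $\pi(X)$ contains at least half of the indicator vectors $\mathbf 1_I$ of the $d$-element sets $I\subseteq[r]$. Their $d$-th tensor powers are linearly independent: for distinct $i_1,\dots,i_d$, coordinate $(i_1,\dots,i_d)$ of $\mathbf 1_I^{\otimes d}$ is nonzero only when $I=\{i_1,\dots,i_d\}$. The linear map $\pi^{\otimes d}$ cannot increase dimension, so the lemma follows. ∎

Suppose $2\le k(\Pi)<\infty$. Put $d=k(\Pi)-1$ and $r=\lfloor\log_pt\rfloor-1$, with $t$ large enough that $r\ge d$. We claim that, even for fixed-rate erasures,
$$Q_\Pi(t)\ge\tfrac12\binom rd.\tag{7}$$

Suppose not. Then, for all large $n$, some online tester makes fewer than $\frac12\binom rd$ queries. Let $V$ be the current set of nonzero points whose values it has received. After each query, the adversary erases every $x\notin V\cup\{0\}$ with
$$x^{\otimes d}\in\operatorname{span}\{v^{\otimes d}:v\in V\}.$$
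By Lemma 7 there are fewer than $p^{r+1}\le t$ such points, so this strategy is legal.

Simulate the tester together with this adversary in the ordinary model, querying $f$ only at unerased points. On every branch, each new nonzero query has $d$-th tensor power outside the span of the earlier ones. We obtain a $d$-independent test of gap $1/3$ whose number of queries does not depend on $n$. This contradicts the minimality of $k(\Pi)$, proving (7) and completing (a).

### 4.3 Parts (b) and (c)

We use a simple criterion. Suppose that for each $i$ there are linear functionals $\lambda_1,\dots,\lambda_k$, all equal to $1$ at $v_i$, such that every other $v_j$ is killed by at least one of them. Applying $\lambda_1\otimes\dots\otimes\lambda_k$ shows that the $v_i^{\otimes k}$ are linearly independent. In particular, for $q\ge2$, any set of at most $q$ pairwise non-proportional nonzero vectors has independent $(q-1)$-th tensor powers.

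**(b)** If $t\ge p$, the adversary can erase all other nonzero multiples of each query. If $Q_\Pi(t)<\infty$, the same simulation gives a constant-query test whose nonzero queries are pairwise non-proportional. By the criterion, $k(\Pi)<\infty$.

**(c)** Let $p=2$ and fix $v_i$. A random functional with $\lambda(v_i)=1$ kills each other nonzero vector with probability $1/2$. We can therefore choose functionals one at a time, each killing at least half of the remaining vectors. After $\lceil\log_2q\rceil$ steps none remain, and the criterion applies.

Now let $\Pi$ be affine-invariant, and run the test on $f(\cdot+w)$ for a uniform $w$. For $v\ne v'$, the vectors $v+w$ and $v'+w$ are linearly dependent with probability $p^{1-n}$. If this happens for two queries on some branch of the chosen tree, reject without querying. The acceptance probability changes by at most $|\Sigma|^qq^2p^{1-n}=o(1)$, and the new test is $(q-1)$-independent. ∎

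**Remark.** Two-sided error is necessary in Theorem 1. Consider triangle-freeness on $\mathbb F_2^n$ and the input $\mathbf 1[x\ne0]$, which is far from triangle-free. For the first $t$ queries, the adversary can erase the sum of each new query with every earlier one. The 1-entries seen then contain no triangle, so the tester's view is consistent with a YES input. Hence one-sided testers need more than $t$ queries, while two-sided testers need only $O(\log t)$.

## 5. Proof of Theorem 3(a)

### 5.1 Transport along a path

Keep the notation of Section 2, and write $K=K_u$ and $F=D_ku$. Fix $b_1,\dots,b_R\in G$. Put $b_0=1$ and $m=R+1$, and define
$$\mu_z=\frac1R\sum_{j=1}^Ru(zb_j)\,a(zb_j)\qquad(z\in G).$$
If the $b_j$ are independent and uniform, then $\mu_z$ is an average of $R$ independent vectors of norm at most $1$ and mean $\mu$. So, for each fixed $z$,
$$\mathbb E\|\mu-\mu_z\|\le R^{-1/2}.\tag{8}$$

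Given a sequence $z_0,\dots,z_\ell\in G$, define a vector and $m\times m$ matrices, with indices $0\le j,j'\le R$, by
$$y_0(j)=F(z_0b_j),\qquad M_i(j,j')=K(z_ib_j,z_{i-1}b_{j'}),\qquad N_i(j,j')=K(z_{i-1}b_j,z_{i-1}b_{j'}).$$
We use the Euclidean norm on $\mathbb R^m$ and the operator norm for linear maps.

**Lemma 8 (stable transport).** Let $\tilde y_0,\tilde M_i,\tilde N_i$ $(1\le i\le\ell)$ be arbitrary approximations to these data, and let $\Delta$ be the sum of the absolute errors in all their entries. Put $\tilde T_i=\tilde M_i(I+\tilde N_i)^{-1}$. Let $\xi$ be coordinate $0$ of $\tilde T_\ell\cdots\tilde T_1\tilde y_0$, clipped to $[-1,1]$. If an inverse does not exist, set $\xi=0$. Then
$$|\xi-F(z_\ell)|\le\sum_{i=0}^{\ell-1}\big(\|\mu-\mu_{z_i}\|+R^{-1/2}\big)+16\,\ell m^2\Delta .$$

*Proof.* *Exact data.* Define $A_z:\mathbb R^m\to\mathcal H$ by $A_zc=\sum_jc_j\,a(zb_j)$, so that $\|A_z\|\le\sqrt m$. Put
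$$B_z=A_z(I+A_z^*A_z)^{-1},\qquad P_z=B_zA_z^* .$$
A singular value $\sigma$ of $A_z$ becomes $\sigma/(1+\sigma^2)$ for $B_z$ and $\sigma^2/(1+\sigma^2)$ for $P_z$. Hence $\|B_z\|\le1$ and $\|P_z\|\le1$. Direct multiplication gives $(I-P_z)A_z=B_z$.

We have $\mu_z=A_zc$ for a vector $c$ with $\|c\|\le R^{-1/2}$. Since $0\preceq P_z\preceq I$, it follows that
$$\|\mu-P_z\mu\|\le\|\mu-\mu_z\|+R^{-1/2}.\tag{9}$$

Now $y_0=A_{z_0}^*\mu$ by (1), while $M_i=A_{z_i}^*A_{z_{i-1}}$ and $N_i=A_{z_{i-1}}^*A_{z_{i-1}}$. Thus $T_i:=M_i(I+N_i)^{-1}$ equals $A_{z_i}^*B_{z_{i-1}}$. For $i\le j$ we obtain
$$T_j\cdots T_i=A_{z_j}^*P_{z_{j-1}}\cdots P_{z_i}B_{z_{i-1}},\qquad y_j:=T_j\cdots T_1y_0=A_{z_j}^*P_{z_{j-1}}\cdots P_{z_0}\mu .$$
Consequently, whatever the length of the product,
$$\|T_j\cdots T_i\|\le\sqrt m,\qquad\|y_j\|\le\sqrt m.\tag{10}$$

Because $b_0=1$, we have $y_\ell(0)=\langle a(z_\ell),P_{z_{\ell-1}}\cdots P_{z_0}\mu\rangle$. The $P_z$ are contractions, so telescoping and (1) give
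$$|y_\ell(0)-F(z_\ell)|\le\sum_{i<\ell}\|\mu-P_{z_i}\mu\|.\tag{11}$$

*Approximate data.* If $\Delta>1/(8\ell m^2)$, the claimed bound exceeds $2$ and holds trivially. So assume $\Delta\le1/(8\ell m^2)$.

Each matrix error has operator norm at most $\Delta\le1/2$, and $N_i$ is positive semidefinite. Hence $(I+\tilde N_i)^{-1}$ exists, has norm at most $2$, and is within $2\Delta$ of $(I+N_i)^{-1}$. Since $\|M_i\|\le m$,
$$\|\tilde T_i-T_i\|\le2\Delta+2m\Delta\le4m\Delta .$$

Put $\tilde y_j=\tilde T_j\tilde y_{j-1}$ and $e=\max_j\|\tilde y_j-y_j\|$. By induction on $j$,
$$\tilde y_j-y_j=T_j\cdots T_1(\tilde y_0-y_0)+\sum_{i=1}^jT_j\cdots T_{i+1}(\tilde T_i-T_i)\tilde y_{i-1}.$$
Using (10),
$$e\le\sqrt m\,\Delta+4\ell m^{3/2}\Delta\,(\sqrt m+e).$$
The coefficient of $e$ on the right is at most $1/2$, so $e\le10\ell m^2\Delta$. Combine this with (9) and (11). Clipping cannot increase the error, because $|F|\le1$. ∎

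### 5.2 The algorithm

We use induction on $k$. The output of every circuit is rounded to $O(\log(2/\varepsilon))$ bits, at a cost of at most $\varepsilon/3$. For $k=1$, output the mean of $u$ over $\lceil4/\varepsilon^2\rceil$ random points.

For $k\ge2$, let $S$ be the given generating set, and put
$$R=\lceil(6\ell/\varepsilon)^2\rceil,\qquad m=R+1,\qquad\varepsilon'=\frac{\varepsilon}{144\,\ell^2m^4}.$$

**Learning phase.**

1. Draw $b_1,\dots,b_R$ uniformly and independently, and set $b_0=1$. Let $S'=\{b_{j'}^{-1}sb_j:s\in S,\ 0\le j,j'\le R\}$.
2. For each $s'\in S'$, recursively learn a circuit $\phi_{s'}$ for $D_{k-1}u_{s'}$ with accuracy $\varepsilon'$. A query to $u_{s'}$ costs two queries to $u$.
3. Independently draw a uniform base point $o\in G$. Estimate each $F(ob_j)$ by averaging $\lceil\varepsilon'^{-2}\rceil$ random terms of its definition. Store the estimates as $\tilde y_0$.

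**The circuit $\phi$, on input $x$.**

1. Write $o^{-1}x=s_1\cdots s_\ell$ with $s_i\in S$. Put $z_i=os_1\cdots s_i$, so that $z_0=o$ and $z_\ell=x$.
2. By the symmetry of $K$, every entry of $M_i$ and $N_i$ has the form $K(w,ws')$, with $w=z_{i-1}b_{j'}$ and $s'\in S'$. Approximate it by $\phi_{s'}(w)$, as justified by (2).
3. Compute $\xi$ from Lemma 8 in exact rational arithmetic, round it, and output it.

The circuit makes no queries to $u$.

**Error.** Let $x$ be uniform. Then $o$ and $o^{-1}x$ are independent. Condition on $o^{-1}x$, on the $b_j$, and on the recursive circuits. For each matrix entry, $s'$ is now fixed, while
$$w=o\,s_1\cdots s_{i-1}b_{j'}$$
is uniform. So the expected error in that entry is $\|\phi_{s'}-D_{k-1}u_{s'}\|_1$. Averaged over the coins of the recursive call, this is at most $\varepsilon'$.

Each entry of $\tilde y_0$ also has expected error at most $\varepsilon'$. There are at most $3\ell m^2$ entries in all, so $\mathbb E\Delta\le3\ell m^2\varepsilon'$.

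The path is independent of the $b_j$, so (8) applies at every $z_i$. Lemma 8 now gives
$$\mathbb E\|\phi-F\|_1\le2\ell R^{-1/2}+48\ell^2m^4\varepsilon'+\varepsilon/3\le\varepsilon .$$

**Time.** Put $X=2\ell/\varepsilon$. There are $X^{O(1)}$ recursive calls, each with parameter $2\ell/\varepsilon'=X^{O(1)}$. The new circuit consists of $X^{O(1)}$ copies of the recursive circuits, together with linear algebra on numbers of polynomial bit length. So the time and the circuit size satisfy a recurrence of the form
$$c_k(X)\le2^{O(k)}X^{O(1)}\,c_{k-1}(X^{O(1)}).$$
This gives $c_k(X)\le X^{2^{O(k)}}$. ∎

## 6. Boosting: Theorem 3(b) and Corollary 4

Given functions $g_1,\dots,g_s$, let $h(x)$ be the first index $\sigma$ maximizing $g_\sigma(x)$, and put $h_\sigma=\mathbf 1[h=\sigma]$.

**Lemma 9.** Given queries to $f_1,\dots,f_s:G\to[0,1]$, one can find in time $(2\ell s/\varepsilon)^{2^{O(k)}}$ circuits $g_1,\dots,g_s:G\to[0,1]$ such that, with probability at least $9/10$, every $\sigma$ satisfies
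$$\|f_\sigma-g_\sigma\|_{U^k}\le\varepsilon\qquad\text{and}\qquad|\langle f_\sigma-g_\sigma,h_\sigma\rangle|\le\varepsilon .$$

*Proof.* Let $\kappa$ be the largest power of $1/2$ not exceeding $\varepsilon^{2^k}/(40s)$. Start with all $g_\sigma=0$. Writing $u_\sigma=f_\sigma-g_\sigma$, define
$$\Phi=\sum_\sigma\|u_\sigma\|_2^2,\qquad\mathcal E=\sum_\sigma\Big(\|u_\sigma\|_{U^k}^{2^k}+\langle u_\sigma,h_\sigma\rangle^2\Big).$$

In one round, do the following for all $\sigma$ simultaneously.

1. Learn $\phi_\sigma$ from $u_\sigma$ by Theorem 3(a), with accuracy $\kappa$.
2. Draw a uniform $x$, and put $\beta_\sigma=u_\sigma(x)h_\sigma(x)$ and $\psi_\sigma=\phi_\sigma+\beta_\sigma h_\sigma$.
3. Replace $g_\sigma$ by $g_\sigma+\kappa\psi_\sigma$, clipped to $[0,1]$.

Given the state before the round, $\mathbb E\sum_\sigma\langle u_\sigma,\psi_\sigma\rangle\ge\mathcal E-s\kappa$. Also $|\psi_\sigma|\le2$, and clipping does not increase $\Phi$. So the new potential $\Phi'$ satisfies
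$$\mathbb E\Phi'\le\Phi-2\kappa\mathcal E+6s\kappa^2 .$$

Initially $\Phi\le s$, and always $\Phi\ge0$. Run $\kappa^{-2}$ rounds, and output the state at the start of a uniformly random round. Summing the last inequality shows that this state has $\mathbb E\mathcal E\le4s\kappa$. By Markov's inequality, $\mathcal E\le\varepsilon^{2^k}$ with probability at least $9/10$. This implies both conclusions.

The circuits $\phi_\sigma$ contain no oracle calls, and $h$ is computed from values $g_\sigma(x)$ that are already available. So each round only appends new gates to one shared circuit, and the sizes add. Bit lengths grow by $O(\log(1/\kappa))$ per round. The time bound follows. ∎

Taking $s=1$ proves Theorem 3(b).

**Proof of Corollary 4.** Apply Lemma 9 to the functions $f_\sigma=\mathbf 1[f=\sigma]$, $\sigma\in\mathbb F_p$, with $k=d+1$ and accuracy $\varepsilon/(2p)$. Output $h$.

Let $\deg P\le d$ and put $P_\sigma=\mathbf 1[P=\sigma]$. This function is the average over $j\in\mathbb F_p$ of the phases $e^{2\pi ij(P-\sigma)/p}$. Multiplication by such a phase preserves the $U^{d+1}$ norm, and this norm dominates the absolute value of the mean. Hence $|\langle u,P_\sigma\rangle|\le\|u\|_{U^{d+1}}$ for every $u$. Therefore
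$$\Pr[f=P]=\sum_\sigma\langle f_\sigma,P_\sigma\rangle\le\sum_\sigma\langle g_\sigma,P_\sigma\rangle+\frac\varepsilon2\le\sum_\sigma\langle g_\sigma,h_\sigma\rangle+\frac\varepsilon2\le\Pr[f=h]+\varepsilon .$$
The middle inequality is the definition of $h$. The other two are the conclusions of Lemma 9. ∎

**Thresholds of polynomials.** Suppose $f=\mathbf 1[\Psi>0]$ on $\mathbb F_2^n$, where $\Psi=\sum_iw_i(-1)^{P_i}$, $\deg P_i\le d$, $\sum_i|w_i|\le W$ and $|\Psi|\ge1$ everywhere. For any $g$ with values in $[0,1]$, we have $(f-g)\Psi\ge|f-g|$ pointwise. Thus
$$\|f-g\|_1\le W\|f-g\|_{U^{d+1}} .$$
Applying Theorem 3(b) and rounding $g$ learns $f$ to error $\varepsilon$ in time $(2nW/\varepsilon)^{2^{O(d)}}$. So polynomial-size majorities of constant-degree polynomials are learnable in polynomial time, with membership queries under the uniform distribution. This extends the results for $d=1$ [Ja] and $d=2$ [ADGG] to every degree.
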